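\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{A braid-weighted index and the non-uniqueness\\ of the Calabi quasimorphism on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We deform a Lagrangian spectral invariant in the symmetric product of the two-sphere by adding a quasimorphism of the braid group to the action. The deformed index is again a quasimorphism, and we pull it back to $Ham(S^2)$. Our main result is that $Ham(S^2)$ carries an infinite-dimensional affine space of Hofer-Lipschitz Calabi quasimorphisms. So the continuous Calabi quasimorphism is not unique, which answers a question of Entov and Polterovich. We also show that a stable quasimorphism is not determined by its symplectic quasi-state.
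\end{abstract}

\section{Introduction and results}

\subsection{Basics on chords and braids}

Let $S^2=\C P^1$ carry the Fubini--Study form $\omega$ of total area $1$, and let $G=Ham(S^2,\omega)$. Entov and Polterovich \cite{EP} constructed a continuous Calabi quasimorphism on $G$ and raised the question of its uniqueness. The answer is Theorem~\ref{main} below. We first describe the objects from which the new quasimorphisms are built.

Fix an even integer $k\geq4$ and a number $a$ with $\frac1{k+1}<a<\frac1k$. Choose disjoint smooth closed discs $D_1,\dots,D_k\subset S^2$, each of area $a$, and put
$$\eta=\frac{(k+1)a-1}{2k-2}>0 .$$
The symmetric product $X=Sym^k(S^2)$ is the projective space $\C P^k$ of binary forms of degree $k$. Let $\Delta\subset X$ be the \emph{discriminant}, which consists of the forms with a multiple root. Its complement $Y$ is the space of unordered $k$-tuples of distinct points. The product form on $(S^2)^k$ descends to a K\"ahler form $\omega_Y$ on $Y$. We regard
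$$T=\partial D_1\times\dots\times\partial D_k\ \subset\ \D=D_1\times\dots\times D_k$$
as subsets of $Y$. The torus $T$ is Lagrangian and $\D$ is contractible. Hence a path $x$ in $Y$ with endpoints in $\D$ defines an element $b(x)$ of the spherical braid group $B=\pi_1(Y,\D)$. A meridian of $\Delta$ is conjugate to a half twist, which we denote by $\sigma$.

Let $\cF$ be the space of smooth compactly supported Hamiltonians on $(0,1)\times Y$. A \emph{chord} of $F\in\cF$ is a trajectory $x:[0,1]\to Y$ of its flow with both endpoints on $T$. We write $F*F'$ for the concatenation, which equals $2F_{2t}$ for $t\leq\frac12$ and $2F'_{2t-1}$ for $t\geq\frac12$. We write $\overline F_t=-F_{1-t}$ for the reversal. The same notation is used for Hamiltonians on $S^2$.

\subsection{The quasimorphism property}

\begin{definition}
A real function $f$ on a group is a \emph{quasimorphism} if its \emph{defect}
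$$D(f)=\sup_{g,h}|f(gh)-f(g)-f(h)|$$
is finite. It is \emph{homogeneous} if $f(g^n)=nf(g)$ for all $g$ and all $n\in\Z$.
\end{definition}

A homogeneous quasimorphism is invariant under conjugation, is additive on commuting elements, and vanishes on elements of finite order. We call a homogeneous quasimorphism $f:B\to\R$ \emph{admissible} if
\begin{equation}\label{adm}
|f(\sigma)|+D(f)\leq\eta .
\end{equation}
Every homogeneous quasimorphism on $B$ has an admissible positive multiple.

In Section 2 we add $f(b(x))$ to the action of each chord $x$. We then take the lowest level at which the unit of the Floer homology of $T$ appears. This number $c_f(F)$ is the \emph{weighted index} of $F$. For $f=0$ it is the usual Lagrangian spectral invariant.

\begin{theorem}\label{quasi}
For every admissible $f$ there is a constant $C$ such that the following hold for all $F,F'\in\cF$.
\begin{itemize}
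\item[(a)] $|c_f(F*F')-c_f(F)-c_f(F')|\leq C$ and $|c_f(F)+c_f(\overline F)|\leq C$.
\item[(b)] $\int_0^1\min(F_t-F'_t)\,dt\leq c_f(F)-c_f(F')\leq\int_0^1\max(F_t-F'_t)\,dt$.
\item[(c)] $\min_x f(b(x))\leq c_f(F)-c_0(F)\leq\max_x f(b(x))$, where $x$ runs over the chords of $F$.
\end{itemize}
\end{theorem}

\subsection{The pullback of $c_f$}

A Hamiltonian $H$ on $S^2$ is \emph{normalized} if every $H_t$ has zero mean. We write $\varphi_H$ for its time-one map. Following \cite{EPZ}, up to a sign convention, we call a homogeneous quasimorphism $m$ on $G$ \emph{stable} if
\begin{equation}\label{stable}
\int_0^1\min(H_t-H'_t)\,dt\leq m(\varphi_H)-m(\varphi_{H'})\leq\int_0^1\max(H_t-H'_t)\,dt
\end{equation}
for all normalized $H,H'$. A stable quasimorphism is Lipschitz with respect to Hofer's metric, in which the path generated by $H$ has length $\int_0^1(\max H_t-\min H_t)\,dt$.

Let $H$ be normalized. After reparametrizing time we may assume that it vanishes for $t$ near $0$ and $1$. Its flow lifts to $Y$, and the lift is generated by
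$$\widehat H_t(\{z_1,\dots,z_k\})=H_t(z_1)+\dots+H_t(z_k).$$
Choose smooth compactly supported functions $\chi_j:Y\to[0,1]$ which, on any given compact set, equal $1$ for all large $j$. Let $\mathrm{Lim}$ denote the limit along a fixed non-principal ultrafilter, and put
$$r_f(H)=\frac1k\,\mathrm{Lim}_j\,c_f(\chi_j\widehat H),\qquad
m_f(\varphi_H)=\lim_{n\to\infty}\frac{r_f(H^{*n})}{n},$$
where $H^{*n}=H^{*(n-1)}*H$.

\begin{corollary}\label{pull}
For every admissible $f$, the function $m_f$ is a well-defined stable homogeneous quasimorphism on $G$.
\end{corollary}

We shall study the Hofer-Lipschitz homogeneous quasimorphisms
$$\psi_f=k\,(m_f-m_0).$$
For large $j$ the chords of $\chi_j\widehat H$ are those of $\widehat H$. Theorem~\ref{quasi}(c) therefore gives the following rule.
\begin{quote}
$(\ast)$ Suppose that $f(b(x))=ns$ for every $n\geq1$ and every chord $x$ of $\widehat{H^{*n}}$. Then $\psi_f(\varphi_H)=s$.
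\end{quote}

\begin{example}\label{ex}
Suppose that $\varphi_H$ permutes the discs $D_i$. The trajectories of $\widehat H$ which start in $\D$ form a connected family of paths with endpoints in $\D$. Hence they all define the same braid $\beta$, and every chord of $\widehat{H^{*n}}$ has braid $\beta^n$. By $(\ast)$ we get $\psi_f(\varphi_H)=f(\beta)$.
\end{example}

\subsection{The Calabi property}

For $U\subset S^2$, let $G_U$ consist of the maps $\varphi_H$ such that every $H_t$ is supported in $U$. Here $H$ is not normalized. An open set $U$ is \emph{displaceable} if $h(U)\cap\overline U=\varnothing$ for some $h\in G$.

\begin{definition}
A homogeneous quasimorphism $\mu$ on $G$ is a \emph{Calabi quasimorphism} if
$$\mu(\varphi_H)=\int_0^1dt\int_{S^2}H_t\,\omega$$
whenever all $H_t$ are supported in one displaceable open set. It is \emph{continuous} if $\mu(\varphi_{H_i})\to\mu(\varphi_H)$ whenever $H_i\to H$ uniformly.
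\end{definition}

Hofer-Lipschitz quasimorphisms are continuous. Entov and Polterovich constructed a Hofer-Lipschitz Calabi quasimorphism $\mu_{EP}$. They also proved that any two continuous Calabi quasimorphisms on $G$ agree on the time-one maps of autonomous Hamiltonians \cite[Section 5]{EP}.

A stable quasimorphism $m$ induces a \emph{symplectic quasi-state}, namely the functional $H\mapsto\int H\omega+m(\varphi_H)$ on $C^\infty(S^2)$. It has also been asked whether a quasimorphism can be recovered from its quasi-state (see \cite{EPZ} and \cite{En}). Our main result is the following.

\begin{theorem}\label{main}
(a) For every $A\in(0,1)$ there is an infinite-dimensional vector space $V_A$ of homogeneous quasimorphisms on $G$ which are Hofer-Lipschitz, are continuous in the $C^0$-topology of $G$, and vanish on $G_U$ for every smooth closed disc $U$ of area at most $A$.

(b) Every element of $\mu_{EP}+V_{1/2}$ is a Hofer-Lipschitz Calabi quasimorphism. In particular, the continuous Calabi quasimorphisms on $Ham(S^2)$ form an infinite-dimensional affine space.

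(c) There are infinitely many affinely independent stable quasimorphisms on $G$ which induce the same symplectic quasi-state.
\end{theorem}

Section 3 contains the proof.

\medskip\noindent\textbf{Remark.} We do not claim that the quasimorphisms in (b) satisfy the sharp inequality \eqref{stable} up to sign, or that those in (c) have the Calabi property. Some authors include stability in the definition of a Calabi quasimorphism. Uniqueness within that smaller class is not decided here.

\subsection{Other quasimorphisms with the Calabi property}

Ben Simon \cite{BS} obtained a continuous Calabi quasimorphism on complex projective space by pulling back Givental's nonlinear Maslov index, and we borrow the idea of a pullback from that paper. One lifts Hamiltonian flows to a larger space which carries an index with the quasimorphism property. Here we lift to the symmetric product. We use a Floer-theoretic index because we need positivity of intersections with $\Delta$. The duality argument at the end of Section~\ref{pfquasi} is adapted from \cite{EP}.

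On $\C P^n$ with $n\geq2$, Kawamoto and Shelukhin \cite{KS} found two independent Entov--Polterovich quasimorphisms by changing the coefficient field. For other manifolds see \cite{En}. Such examples are distinguished by autonomous Hamiltonians, which is impossible on $S^2$. Jia and Webb \cite{JW} used hyperbolic graphs of curves to construct quasimorphisms on $G$ which vanish on all discs of area at most $A$. This already gives non-uniqueness when continuity is dropped. To our knowledge their construction gives no control in Hofer's metric.

The torus $T$, the parameter $\eta$ and the undeformed invariant come from the work of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CG}; see also \cite{MS,PS1}. Their quasimorphisms have the Calabi property on small discs. Morabito \cite{Mo} used intersections with $\Delta$ to bound Hofer's norm from below by linking numbers. The closest work is that of Polterovich and Shelukhin \cite{PS2}. They combine Floer theory in $Sym^4(S^2)$ with braids and half twists, and prove among other things that the space of equators has infinite Hofer diameter. The idea that a half twist costs Floer energy belongs to these papers.

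The passage from quasimorphisms on braid groups to quasimorphisms on $G$ goes back to Gambaudo and Ghys \cite{GG}, who integrate over the configuration space. We put the braid quasimorphism into the action filtration instead, and this is what makes the result Hofer-Lipschitz.

\section{Preliminaries on the weighted index}

The form $\omega_Y$ does not extend smoothly to $X$. We replace it by a form in which each intersection with $\Delta$ carries area $\eta$. Let $I$ be the complex structure of $X$.

\begin{lemma}\label{form}
Let $K\subset Y$ be a compact set containing $\D$. There is a K\"ahler form $\Omega$ on $(X,I)$, equal to $\omega_Y$ near $K$, with the following properties.

(a) On $H_2(X,T)$, the area is $a/2$ times the Maslov index. The minimal Maslov number of $T$ is $2$.

(b) Let $S$ be a connected non-compact Riemann surface. Let $u:S\to X$ be a smooth map which sends the complement of a compact set into $K$ and is $I$-holomorphic on $S'=u^{-1}(X\setminus K)$. Then $u$ meets $\Delta$ in finitely many points, each of positive multiplicity, and
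$$\int_{S'}u^*\Omega\ \geq\ \eta\,(u\cdot\Delta).$$
\end{lemma}

\begin{proof}
Write $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\lambda=1+(2k-2)\eta=(k+1)a$. For a non-zero binary form $P=\ell_1\cdots\ell_k$ with linear factors $\ell_i$, put
$$h(P)=\sum_i\log\|\ell_i\|^2,\qquad \Phi(P)=h(P)+\eta\log|\mathrm{disc}\,P|^2 .$$
The function $h$ is well defined and continuous. Over $Y$ both functions are smooth, and $dd^c\Phi=dd^ch=\omega_Y$. Here and below, potentials are evaluated on local holomorphic sections of $\C^{k+1}\setminus0\to X$. The discriminant has degree $2k-2$, so $\Phi-\lambda\log\|P\|^2$ descends to $X$. It is finite on $Y$ and tends to $-\infty$ along $\Delta$.

Let $M(s,t)$ be a regularized maximum. That is, $M$ is smooth, convex and non-decreasing in each variable, it satisfies $M(s+c,t+c)=M(s,t)+c$, and it equals $\max(s,t)$ when $|s-t|\geq1$. Set
$$\Phi_R=M\big(\Phi,\ \lambda\log\|P\|^2-R\big),\qquad\Omega=dd^c\Phi_R .$$
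Near $\Delta$ we have $\Omega=\lambda\omega_{FS}$. On $Y$, convexity gives $\Omega\geq M_s\omega_Y+M_t\lambda\omega_{FS}$, where the partial derivatives $M_s,M_t$ are non-negative and have sum $1$. So $\Omega$ is K\"ahler, and a line has area $\lambda$. For large $R$ we have $\Phi_R=\Phi$ near $K$.

The group $H_2(X,T)$ is generated by the line and by the $k$ coordinate discs of $\D$. The line has area $(k+1)a$ and Maslov index $2(k+1)$. Each disc has area $a$ and Maslov index $2$. This proves (a).

The closure of every component of $S'$ meets $u^{-1}(K)$, so no component is mapped into $\Delta$. Hence the compact set $u^{-1}(\Delta)$ is finite, and the multiplicities are positive. Locally on $S'$, the function $h\circ u$ is continuous and is subharmonic off a finite set, so it is subharmonic. By the Poincar\'e--Lelong formula, $\nu=dd^c(\Phi\circ u)$ is thus a positive measure on $S'$ which gives mass at least $\eta\,(u\cdot\Delta)$ to $u^{-1}(\Delta)$.

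The function $\rho=(\Phi_R-\Phi)\circ u$ is integrable, has compact support in $S'$, and satisfies $dd^c\rho=u^*\Omega-\nu$. Choose a smooth compactly supported $\theta:S'\to[0,1]$ equal to $1$ near the support of $\rho$. Then
$$\int_{S'}u^*\Omega\geq\int\theta\,u^*\Omega=\int\theta\,d\nu\geq\eta\,(u\cdot\Delta),$$
which proves (b).
\end{proof}

We use the Floer theory of the monotone torus $T\subset(X,\Omega)$ over $\mathbb F_2$, with one restriction on the auxiliary data. All Hamiltonian terms have compact support in $Y$. All almost complex structures are compatible with $\omega_Y$ on $Y$ and equal $I$ outside a compact subset of $Y$.

Given finitely many such data, we choose $K$ so that its interior contains $\D$ and all these compact sets, and we take $\Omega$ from Lemma~\ref{form}. They are then ordinary Floer data on $(X,\Omega)$. The Floer equations do not depend on the choice of a large $R$. Neither do the actions, because $\Phi_R-\Phi_{R'}$ is a smooth function on $X$ which vanishes near $K$.

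The restriction does not affect the usual constructions. Every curve with boundary on $T$ passes through the interior of $K$, where the data can be perturbed freely, so transversality holds for generic data. A sphere bubble has Chern number at least $k+1$, so none occurs in a moduli space of index at most two.

Call $F$ \emph{regular} if its time-one map takes $T$ to a torus transverse to $T$. Every $F\in\cF$ is a $C^\infty$-limit of regular Hamiltonians with supports in a fixed compact set. For regular $F$, the complex $CF(F)$ is generated by the capped chords $\hat x=(x,w)$, where cappings of equal area are identified. It is finite-dimensional in each degree. The action is
$$\cA_F(\hat x)=\int_0^1F_t(x(t))\,dt-\int w^*\Omega .$$
For a solution $u$ of a Floer equation, $E(u)$ denotes its geometric energy. The energy density is non-negative, and equals $u^*\Omega$ on $u^{-1}(X\setminus K)$. We collect the known facts that we need in one statement.

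\begin{theorem}\label{floer}
Let $F,F'$ be regular and let $\varepsilon>0$.

(a) The differential of $CF(F)$ counts strips $u$ from $\hat x$ to $\hat y$, and these satisfy $E(u)=\cA_F(\hat x)-\cA_F(\hat y)$.

(b) Continuation maps identify the homologies of all these complexes with one graded space $HF$. The map $CF(F)\to CF(F')$ can be chosen to count strips with
$$E(u)\leq\cA_F(\hat x)-\cA_{F'}(\hat y)+\int_0^1\max(F'_t-F_t)\,dt+\varepsilon .$$

(c) $HF$ is an associative algebra. If $F''$ is regular and close enough to $F*F'$, the product is induced by a map $CF(F)\otimes CF(F')\to CF(F'')$. This map counts discs with three boundary punctures and boundary on $T$, which satisfy
$$E(u)\leq\cA_F(\hat x)+\cA_{F'}(\hat x')-\cA_{F''}(\hat y)+\varepsilon .$$

(d) Reversal of chords identifies $CF_{k-*}(\overline F)$ with the dual complex of $CF_*(F)$, and changes the sign of the action.

(e) $HF$ has a unit $e\neq0$ of degree $k$. It is an algebra over $\mathbb F_2[q,q^{-1}]$, where $\deg q=-2$. It is generated by classes $v_1,\dots,v_k$ of degree $k-1$, with
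$$v_i^2\in\mathbb F_2\,qe,\qquad v_iv_j+v_jv_i=qe\quad(i\neq j).$$
\end{theorem}

For (a)--(d) see \cite{Oh,BC1,LZ}. For (e), the count of Maslov index two discs on $T$ gives the potential $x_1+\dots+x_k+(x_1\cdots x_k)^{-1}$, as for the Clifford torus \cite[Section 5]{CG}. This count does not depend on the K\"ahler form. The point $(1,\dots,1)$ is critical, and so $HF$ is the Clifford algebra of the quadratic part of the potential at that point. See \cite{Cho,BC2}, and \cite{Sm} for arbitrary characteristic.

The next lemma is the reason why the action can be deformed.

\begin{lemma}\label{key}
Let $f$ be admissible and let $u$ be a curve counted in Theorem~\ref{floer}(a), (b) or (c), with output chord $y$. Put $\beta=b(x)$ in the first two cases and $\beta=b(x)b(x')$ in the third. Then
$$|f(b(y))-f(\beta)|\leq E(u).$$
\end{lemma}

\begin{proof}
The torus $T$ and all the chords lie in the interior of $K$. So Lemma~\ref{form}(b) applies to the interior of the domain of $u$, and gives $E(u)\geq\eta N$, where $N=u\cdot\Delta$.

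Near each point of $u^{-1}(\Delta)$, add a small generic constant to $u$ in an affine chart, and cut this perturbation off away from the point. The new map meets $\Delta$ transversally, in exactly $N$ smooth points of $\Delta$. Its boundary consists of the chords and of arcs in $T\subset\D$. Therefore $b(y)$ is the product of $\beta$ with $N$ conjugates of $\sigma^{\pm1}$. By \eqref{adm}, each of these factors changes $f$ by at most $\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{quasi}}\label{pfquasi}

Define the \emph{weighted action} by
$$\cA^f_F(\hat x)=\cA_F(\hat x)+f(b(x)).$$
By Theorem~\ref{floer}(a) and Lemma~\ref{key}, the differential does not increase it. For regular $F$ and a non-zero homogeneous class $\alpha\in HF$, put
$$c(\alpha;F)=\min_{[z]=\alpha}\ \max_{\hat x\in z}\ \cA_F^f(\hat x),\qquad c_f(F)=c(e;F).$$
The minimum is over cycles $z$, and the maximum is over the generators which occur in $z$. Clearly $c(\alpha+\alpha';F)\leq\max\{c(\alpha;F),c(\alpha';F)\}$.

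Theorem~\ref{floer}(b) and Lemma~\ref{key} give
$$c(\alpha;F')\leq c(\alpha;F)+\int_0^1\max(F'_t-F_t)\,dt .$$
Hence $c(\alpha;F)$ does not depend on the almost complex structure, and it extends by continuity to all $F\in\cF$. This proves (b).

For regular $F$, part (c) is immediate from the definition. For general $F$, approximate in $C^\infty$ by regular Hamiltonians. By compactness, each chord of a good approximation is uniformly close to a chord of $F$, and so has the same braid. Part (c) follows in the limit.

We turn to (a). Since $D(f)\leq\eta$, Theorem~\ref{floer}(c) and Lemma~\ref{key} give
\begin{equation}\label{tri}
c(\alpha\alpha';F*F')\leq c(\alpha;F)+c(\alpha';F')+\eta\qquad\text{if }\alpha\alpha'\neq0 .
\end{equation}
By continuity this holds for all $F,F'\in\cF$. We also have
\begin{equation}\label{rep}
c(\alpha;0*F)=c(\alpha;F)=c(\alpha;F*0).
\end{equation}
Indeed, these Hamiltonians are joined by continuous families of time reparametrizations of $F$. For regular $F$, the degrees, actions and braids of the capped chords do not change in such a family. So $c(\alpha;\cdot)$ varies continuously in a finite set and is constant. The general case follows by continuity.

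We claim that there is a constant $C_1$ such that
\begin{equation}\label{comp}
|c(\alpha;F)-c(e;F)|\leq C_1\qquad\text{for all }F\in\cF\text{ and }0\neq\alpha\in HF_0 .
\end{equation}
The set $HF_0$ is finite, so we may fix $\alpha$. Since $\alpha=\alpha e$, formulas \eqref{tri} and \eqref{rep} give $c(\alpha;F)\leq c(e;F)+c(\alpha;0)+\eta$.

For the opposite inequality put $w_i=\sum_{l\neq i}v_l$. As $k$ is even, Theorem~\ref{floer}(e) gives
$$w_iv_j+v_jw_i=\delta_{ij}\,qe .$$
So the derivation $\gamma\mapsto q^{-1}(w_i\gamma+\gamma w_i)$ deletes $v_i$ from every monomial $v_{i_1}\cdots v_{i_r}$, $i_1<\dots<i_r$, which contains it, and kills the other such monomials. Write $\alpha$ as a sum of distinct monomials of this kind, multiplied by powers of $q$. Choose a longest one, and apply the derivations corresponding to its factors. The result is a power of $q$ times $e$. Thus
$$e=\sum_l\gamma_l\,\alpha\,\gamma_l'$$
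is a finite sum of non-zero terms of degree $k$, with $\gamma_l,\gamma_l'$ homogeneous. By \eqref{tri} and \eqref{rep},
$$c(e;F)\leq c(\alpha;F)+\max_l\big(c(\gamma_l;0)+c(\gamma_l';0)\big)+2\eta .$$
This proves \eqref{comp}.

Now let $F$ be regular. Reversing a chord inverts its braid, and $f(\beta^{-1})=-f(\beta)$. So the duality of Theorem~\ref{floer}(d) changes the sign of the weighted action. It identifies the unit in the homology of $CF(\overline F)$ with a non-zero functional $\xi$ on $HF_0$. A cocycle representing $\xi$ can be supported on generators of weighted action at least $\tau$ exactly when $\xi$ vanishes on all cycles made of generators of weighted action less than $\tau$. Hence
$$c_f(\overline F)=-\min\{c(\alpha;F):\ \alpha\in HF_0,\ \xi(\alpha)\neq0\}.$$
Together with \eqref{comp} this gives $|c_f(F)+c_f(\overline F)|\leq C_1$. By continuity the same holds for every $F\in\cF$.

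Finally, \eqref{tri} gives $c_f(F*F')\leq c_f(F)+c_f(F')+\eta$. Since $\overline{F*F'}=\overline{F'}*\overline F$, we also get
\begin{align*}
c_f(F*F')&\geq-c_f(\overline{F'}*\overline F)-C_1\\
&\geq-c_f(\overline{F'})-c_f(\overline F)-\eta-C_1\\
&\geq c_f(F)+c_f(F')-\eta-3C_1 .
\end{align*}
So (a) holds with $C=3C_1+\eta$. \qed

\subsection{Proof of Corollary~\ref{pull}}

If $H,H'$ are normalized, then $\min(H_t-H_t')\leq0\leq\max(H_t-H'_t)$. Therefore
$$k\min(H_t-H'_t)\leq\chi_j(\widehat H_t-\widehat{H'_t})\leq k\max(H_t-H_t').$$
By Theorem~\ref{quasi}(b), the sequence defining $r_f(H)$ is bounded, and $r_f(H)-r_f(H')$ satisfies the bounds in \eqref{stable}. The map $H\mapsto\chi_j\widehat H$ commutes with concatenation and reversal, so $r_f$ satisfies Theorem~\ref{quasi}(a) as well.

Next we show that $r_f$ is bounded on loops. Suppose that $H$ generates a contractible loop in $G$. Choose a contraction through loops with normalized Hamiltonians $H^s$ which vanish for $t$ near $0$ and $1$, where $H^0=0$ and $H^1=H$. Each orbit of $H^s$ in $S^2$, capped by its trace under the contraction, has action $0$. This is the standard invariance of the normalized action under homotopy \cite{Sch}.

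For large $j$, all trajectories of all $\widehat{H^s}$ which start on $T$ stay in the interior of $\{\chi_j=1\}$. So every chord of $\chi_j\widehat{H^s}$ has trivial braid and has a capping of action $0$. By Lemma~\ref{form}(a), all actions lie in $a\Z$. Approximation by regular Hamiltonians shows that $c_0(\chi_j\widehat{H^s})\in a\Z$. Being continuous in $s$, this number is constant. It equals $c_f(\chi_j\widehat{H^s})$ by Theorem~\ref{quasi}(c). Hence $r_f(H)=r_f(0)$.

If $H$ generates an arbitrary loop, then $H*H$ generates a contractible one, because $\pi_1(G)=\Z/2$. So $r_f$ is bounded on all loops.

If $\varphi_H=\varphi_{H'}$, then $H*\overline{H'}$ generates a loop, and so $|r_f(H)-r_f(H')|$ is bounded independently of $H$ and $H'$. Thus $r_f$ defines a quasimorphism on $G$ up to a bounded error, and $m_f$ is its homogenization. To obtain \eqref{stable}, apply the bounds for $r_f$ to $H^{*n}$ and $H'^{*n}$, divide by $n$ and pass to the limit. Hamiltonians which do not vanish near $t=0,1$ are reduced to this case by a common reparametrization of time. \qed

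\section{Proof of Theorem~\ref{main}}

Fix $A\in(0,1)$. Choose an even $k\geq6$ with $2/k\leq1-A$, and any $a$ with $\frac1{k+1}<a<\frac1k$. Then $2a<1-A$. Join $D_1$ to $D_2$ by an arc which avoids the other discs, and thicken the union slightly. We obtain a smooth closed disc $W$ of area less than $1-A$, which contains $D_1\cup D_2$ in its interior and is disjoint from $D_3,\dots,D_k$.

The group $B$ maps onto the mapping class group of the sphere with $k$ punctures, one in each $D_i$. The curve $\partial W$ is essential in this punctured sphere. Let $B_W\subset B$ be the stabilizer of its isotopy class.

\subsection{Step 1}

We first move the support away from two of the circles, so that two strands of every chord stand still.

\begin{lemma}\label{vanish}
Let $f$ be admissible and vanish on $B_W$. Then $\psi_f$ vanishes on $G_U$ for every smooth closed disc $U$ of area at most $A$.
\end{lemma}

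\begin{proof}
The open disc $S^2\setminus W$ has area greater than $A$, so some element of $G$ displaces $U$ from $W$. Since $\psi_f$ is invariant under conjugation, we may assume that $U\cap W=\varnothing$.

Let $\varphi\in G_U$. Then $\varphi=\varphi_H$ for a normalized $H$ whose flow fixes $W$ pointwise. Let $x$ be a chord of $\widehat{H^{*n}}$. The two strands of $x$ which start on $\partial D_1$ and $\partial D_2$ are constant. The other $k-2$ strands never enter $W$, and they end on $\partial D_3,\dots,\partial D_k$ in some order. When we close $x$ up inside $\D$, we therefore get a loop of configurations in which no point meets $\partial W$.

This motion extends to an isotopy of $S^2$ which fixes $\partial W$. Hence $b(x)\in B_W$ and $f(b(x))=0$. Rule $(\ast)$ gives $\psi_f(\varphi)=0$.
\end{proof}

\subsection{Step 2}

We now show that Lemma~\ref{vanish} applies to an infinite independent family. We use two known results.

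\begin{itemize}
\item The mapping class group of a sphere with at least five punctures has an infinite-dimensional space of homogeneous quasimorphisms which vanish on the stabilizer of every essential simple closed curve. This is due to Bestvina and Fujiwara \cite{BF}. Their quasimorphisms are bounded by a multiple of the displacement of a base vertex in the curve graph, so the homogenizations vanish on elements which fix a vertex.
\item A homogeneous quasimorphism on the Hamiltonian group of a closed surface is $C^0$-continuous if it vanishes on $G_U$ for all discs $U$ of sufficiently small area. This is due to Entov, Polterovich and Py \cite{EPP}.
\end{itemize}

By the first result, after pulling back to $B$ and rescaling, there are linearly independent admissible quasimorphisms $f_1,f_2,\dots$ which vanish on $B_W$. Let $V_A$ be the span of the $\psi_{f_i}$. Its elements are Hofer-Lipschitz by Corollary~\ref{pull}. They vanish on $G_U$ for discs of area at most $A$ by Lemma~\ref{vanish}. By the second result they are $C^0$-continuous.

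It remains to check that the $\psi_{f_i}$ are linearly independent. Every mapping class of the punctured sphere has an area-preserving representative which permutes the discs $D_i$. To see this, choose a representative which permutes the discs and preserves area near them, and correct it on the connected complement by Moser's argument. An area-preserving diffeomorphism of $S^2$ is Hamiltonian.

The $f_i$ factor through the mapping class group. So for every $\beta\in B$, Example~\ref{ex} provides $\varphi\in G$ with
$$\psi_{f_i}(\varphi)=f_i(\beta)\qquad\text{for all }i.$$
A linear relation among the $\psi_{f_i}$ would thus give the same relation among the $f_i$. This proves (a).

\subsection{Step 3}

From now on $A=\frac12$. We must pass from discs to arbitrary displaceable sets.

\begin{lemma}\label{disp}
Every $\psi\in V_{1/2}$ vanishes on $G_U$ for every displaceable open set $U$.
\end{lemma}

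\begin{proof}
Let $h$ displace $U$, and let all $H_t$ be supported in $U$. Then $H$ is a uniform limit of Hamiltonians with compact support in $[0,1]\times U$. Since $\psi$ is Hofer-Lipschitz, we may assume that $H$ is supported in the interior of a compact subsurface of $U$. Then $\varphi_H$ is a product of commuting maps, one for each component of the subsurface, and $\psi$ is additive on this product. So it suffices to show that each component $N$ lies in a closed disc of area less than $\frac12$.

The components of $S^2\setminus N$ are open discs. One of them, say $Z$, contains $h(N)$. The connected compact set $S^2\setminus Z$ misses $h(N)$, so it lies in $h(Z')$ for some component $Z'$ of $S^2\setminus N$. Therefore
$$\mathrm{area}(Z)+\mathrm{area}(Z')>1 .$$
One of $Z,Z'$ has area greater than $\frac12$, and its complement is the required disc.
\end{proof}

By Lemma~\ref{disp}, adding an element of $V_{1/2}$ to $\mu_{EP}$ does not change it on any $G_U$ with $U$ displaceable. The sum is homogeneous and Hofer-Lipschitz. This proves (b).

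In particular, $\mu_{EP}$ and $\mu_{EP}+\psi_{f_i}$ are continuous Calabi quasimorphisms. By \cite[Section 5]{EP} they agree on the time-one maps of autonomous Hamiltonians, so $\psi_{f_i}$ vanishes on these maps. Hence the stable quasimorphisms
$$m_{f_i}=m_0+\tfrac1k\,\psi_{f_i}$$
all induce the same quasi-state as $m_0$. They are affinely independent by Step 2. This proves (c). \qed

\end{document}
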